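\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\E{\mathbb E}
\def\Sym{\mathbb S}\def\Ten{\mathbb T}
\def\D{\mathcal D}\def\A{\mathcal A}\def\F{\mathcal F}\def\H{\mathcal H}
\def\N{\mathcal N}\def\M{\mathcal M}
\def\dv{\operatorname{div}}\def\ep{\varepsilon}\def\tK{\widetilde K}

\title{\bf Unique Continuation and Applications for Almost Every Anisotropic Elastic Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Weak unique continuation is proved for the system of linear elasticity with almost every anisotropic stiffness tensor, in every dimension $d\ge2$, in the static case or at a fixed frequency. Adding a suitable smooth random field to an arbitrary H\"older tensor produces the property with probability one, so the property is prevalent in $C^r$ for all $0<r\le\infty$. No material symmetry and no condition on characteristic roots is assumed. A stability estimate is obtained for finitely smooth noise. As applications, uniqueness in the Cauchy problem and Runge approximation hold for almost every medium.
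\end{abstract}

\section{Introduction}

The purpose of this paper is to prove unique continuation for fully anisotropic elastic media whose stiffness tensor is typical in the sense of measure. The property underlies much of the theory of inverse problems and scattering for elastic bodies. It has been obtained through Carleman estimates for special classes of tensors. We shall instead study the minimal energy of an associated control problem, and use shifts of the random tensor to restrict how this energy varies in space.

We begin with the equation. Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain. Let $\Sym$ be the space of symmetric $d\times d$ matrices, with scalar product $\beta:\eta$, and let $\Ten$ be the space of symmetric linear operators on $\Sym$. For $d=3$, $\Ten$ is the $21$-dimensional space of stiffness tensors. We fix an orthonormal basis of $\Ten$. For $A:\Omega\to\Ten$ consider
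\begin{equation}\label{eq}
P_Au:=-\dv(A\,\D u)-\kappa^2\varrho u=0,\qquad \D u=\tfrac12(\nabla u+\nabla u^T).
\end{equation}
The frequency $\kappa\ge0$ and the measurable density $\varrho$ are fixed, and $\varrho$ lies between two positive constants. We say that $A$ has the \emph{unique continuation property} if, on every connected open set $U\subset\Omega$ where $A$ is positive definite, a solution $u\in H^1_{\rm loc}(U;\R^d)$ that vanishes on a nonempty open set vanishes identically.

For isotropic media the following result is known, after earlier work including \cite{DR,AM}.

\begin{thm}[\cite{LNUW}]
Let $\kappa=0$ and $A\eta=2\mu\eta+\lambda(\operatorname{tr}\eta)I$, with $\mu$ Lipschitz, $\lambda$ bounded, and $\mu$, $\lambda+2\mu$ bounded below by a positive constant. Then a nonzero solution of \eqref{eq} in a domain cannot vanish to infinite order at any point.
\end{thm}

For anisotropic media, the available results assume analyticity, or at least Lipschitz regularity together with structural conditions on the symbol; see \cite{NW} for the plane and \cite{HLNS} for general systems. The case of general anisotropic tensors with rough coefficients is recorded as an open problem in \cite{KSS}. Some restriction is unavoidable. Smooth elliptic operators of higher order can violate unique continuation \cite{Pl61}, and so can scalar second order operators with H\"older coefficients \cite{Pl63,Mi}. Indeed, let $\dv(a\nabla w)=0$ be Miller's example in three variables. The antiplane displacement $w(x_1,x_2,x_3)e_4$ then gives a static counterexample for \eqref{eq} in dimension $d\ge4$: let $A$ act as $a$ on the entries $(\eta_{41},\eta_{42},\eta_{43})$ and as the identity on the others.

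We show that such tensors form a null set. Fix $\alpha\in(0,1)$ and $0\le\varphi\in C_c^\infty(B(0,1))$ with $\int\varphi=1$, and write $\varphi_{y,s}=\varphi((\cdot-y)/s)$. Our assumption on the noise is the following.

\medskip\noindent{\bf (A)} \emph{$\xi$ is a random field with paths in $C^\alpha(\overline\Omega;\Ten)$. There is a nondecreasing sequence $\omega_j\ge1$, with $\omega_j=O((\log\log j)^{1/d})$, such that for all large $j$, all $y\in2^{-j}\Z^d$ with $B(y,2^{-j})\subset\Omega$, and all basis elements $E$,
$$\xi=\xi'+\zeta\,\varphi_{y,2^{-j}}E,$$
where $\zeta$ is a real random variable, independent of $\xi'$, with density at most $2^{j\omega_j}$.}

\medskip
For example, {\bf (A)} holds with constant $\omega_j$ for any Gaussian field with $C^\alpha$ paths whose Cameron--Martin space contains a Sobolev space $H^\sigma_0(\Omega;\Ten)$ continuously. This covers fields with independent Mat\'ern components. To see it, project $\xi$ on the Cameron--Martin direction $\varphi_{y,2^{-j}}E$. A smooth example is
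\begin{equation}\label{series}
\xi=\sum_{j\ge1}2^{-j\omega_j}\sum_{y\in2^{-j}\Z^d}\sum_E\zeta_{j,y,E}\,\varphi_{y,2^{-j}}E,\qquad \omega_j=(\log\log(j+16))^{1/d},
\end{equation}
with independent $\zeta_{j,y,E}$ uniform on $[-1,1]$. Since $\omega_j\to\infty$, its law has compact support in $C^\infty(\overline\Omega;\Ten)$. Any nonzero multiple of it also satisfies {\bf (A)}.

\begin{thm}\label{T1}
Assume {\bf (A)} and let $A_0\in C^\alpha(\overline\Omega;\Ten)$. Then $A_0+\xi$ has the unique continuation property almost surely.
\end{thm}

The exceptional event does not depend on the solution, on $U$, or on the set where the solution vanishes. When the noise has finite smoothness, the conclusion is quantitative.

\begin{thm}\label{T2}
Assume {\bf (A)} with bounded $\omega_j$, and let $A=A_0+\xi$ with $A_0\in C^\alpha(\overline\Omega;\Ten)$. Almost surely, for every connected open $U\subset\Omega$ on which $A$ is positive definite, every ball $B\subset U$ and every compact $X\subset U$, there are $C,\gamma>0$ such that
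$$\sup_X|\D u|\le C\exp\big[-(\log(1/\delta))^\gamma\big]$$
whenever $P_Au=0$ in $U$, $\|u\|_{H^1(U)}\le1$ and $\sup_B|\D u|\le\delta<1$.
\end{thm}

Following \cite{HSY}, a subset of a complete metric vector space is \emph{prevalent} if its complement lies in a Borel set all of whose translates are null for one compactly supported probability measure.

\begin{cor}\label{C}
For every $0<r\le\infty$, the unique continuation property is prevalent in $C^r(\overline\Omega;\Ten)$.
\end{cor}

These results settle the question for almost every tensor only. We do not decide whether every smooth tensor has the property, and our null set depends on $\kappa$ and $\varrho$.

Here is the idea of the proof. Let $e^{2h(x)}$ be the least energy of a distant force that produces unit strain at $x$ while leaving a given ball almost unstrained. If unique continuation fails, $h$ drops steeply just outside the ball. For most shifts of the tensor, the optimal displacements depend on the shift at only a moderate relative rate. This forces the Green matrix between points of low and of high energy to be nearly of small rank. On the other hand, each small ball in which $h$ drops adds to this rank. A length--area argument shows that the two facts are incompatible with a steep drop.

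Several ingredients are borrowed. Minimal energy controls are classical \cite{Za}. Subharmonic estimates for determinants of randomly perturbed operators appear in \cite{GS,HS}. Lemma \ref{width} is a version for systems of the width estimates of \cite{BL,HMP}. The last step is the Loewner estimate, in a discrete form close to \cite{HK}.

Theorems \ref{T1} and \ref{T2} and Corollary \ref{C} are proved in Section 2. Section 3 applies them to the Cauchy problem and to Runge approximation.

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

The main work is local. Fix $m\ge1$ and balls $B_t=B(x_0,tR)$ with $B_6\subset\Omega$. Let $\A$ be the convex set of tensor fields with $A\ge1/m$ on $B_6$ and $\|A\|_{C^\alpha(B_6)}\le m$. We take $R\le R_0$, where $R_0$ depends only on $d,\alpha,m,\kappa,\varrho,\varphi$ and is fixed in Lemma \ref{basic} and Proposition \ref{rank}.

Constants $c,C>0$ are uniform on $\A$. In Lemma \ref{basic}, Lemma \ref{third} and Proposition \ref{rank} they do not depend on $R$; elsewhere they may. We write $\mathfrak a$ for the bilinear form of $P=P_A$, $\sigma_n$ for the $n$-th singular value, and $tb$ for the concentric dilate of a ball $b$. For Schauder estimates we refer to \cite{GM}.

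\begin{lem}\label{basic}
Let $A\in\A$ and $b=B(x,r)\subset B_5$.
\begin{enumerate}
\item[$(1)$] $\mathfrak a(v,v)\ge c\|\nabla v\|_2^2$ for $v\in H_0^1(B_5)$.
\item[$(2)$] If $Pv=0$ in $b$, then $\sup_{\frac12b}|\D v|+r^\alpha[\D v]_{C^\alpha(\frac12b)}\le Cr^{-d/2}\|\D v\|_{L^2(b)}$.
\item[$(3)$] If $Pv=0$ near $\bar b$, then $|\D v(x)|\le C\max_{\partial b}|\D v|$.
\end{enumerate}
\end{lem}

\begin{proof}
For small $R_0$, (1) follows from the inequalities of Korn and Poincar\'e.

For (2), write $v=p+w$, where $p$ is the projection of $v$ in $L^2(b;\varrho\,dx)$ on the infinitesimal rigid motions. Korn's inequality gives $\|w\|_2+r\|\nabla w\|_2\le Cr\|\D v\|_2$ on $b$. Testing the equation with $\chi^2p$, for a standard cutoff $\chi$ of $b$, gives $\kappa^2\|\chi p\|_2\le Cr^{-1}\|\D v\|_2$. As $p$ is affine, $\kappa^2\sup_b|p|\le Cr^{-1-d/2}\|\D v\|_2$. The Schauder estimate for $Pw=\kappa^2\varrho p$ now yields (2).

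For (3), test the equation with $w$ and use the trace inequality:
$$\int_b\big(A\D v:\D v-\kappa^2\varrho|w|^2\big)=\int_{\partial b}(A\D v)n\cdot w\le Cr^{d/2}\|\D v\|_2\max_{\partial b}|\D v|.$$
For small $R_0$ the left side is at least $c\|\D v\|_2^2$. So (3) follows from (2).
\end{proof}

Let $G:H^{-1}(B_5)\to H_0^1(B_5)$ be the inverse of $P$, and let $\H_t$ be the space of solutions in $H^1(B_t)$. We shall also use the complex tensors
\begin{equation}\label{cx}
A+\theta\varphi_{y,s}E,\qquad\theta\in\mathbb C,\quad|\theta|<4s,
\end{equation}
for small $s$. They are within $Cs^{1-\alpha}$ of $A$ in $C^\alpha$. Hence the real part of the Hermitian form stays coercive, $G$ is holomorphic in $\theta$ and bounded, and the estimate $\sup_{B_2}|\D v|\le C\|v\|_{H^1(B_{5/2})}$ for solutions remains true.

\begin{lem}\label{width}
For $A\in\A$, and for the tensors \eqref{cx}, the restriction map $\H_3\to\H_{5/2}$ satisfies $\sigma_n\le C\exp(-cn^{1/(d-1)})$.
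\end{lem}

\begin{proof}
Let $k$ be large and $t_i=3-i/(2k)$. We factor the map into the $k$ restrictions $\H_{t_i}\to\H_{t_{i+1}}$, each of norm at most $1$. Let $Y$ be the middle third of the shell $B_{t_i}\setminus B_{t_{i+1}}$. Coercivity gives Caccioppoli's inequality
$$\|v\|_{H^1(B_{t_{i+1}})}\le Ck\|v\|_{L^2(Y)},\qquad v\in\H_{t_i}.$$
In particular each restriction is compact.

Cover $Y$ by at most $N=\lceil C_\delta k^{d-1}\rceil$ nonoverlapping cubes of side $\delta/k$ contained in the shell. If $v$ has mean zero on every cube, Poincar\'e's inequality bounds the right side by $C\delta\|v\|_{H^1(B_{t_i})}$. Fix $\delta$ with $C\delta\le1/2$. Then each restriction has $\sigma_{dN+1}\le1/2$.

By Horn's inequality \cite{GK}, the product of the first $2dN$ singular values of the composition is at most $2^{-kdN}$. Thus $\sigma_{2dN}\le2^{-k/2}$, which is the assertion.
\end{proof}

We next bound a rank from below. Put $A_*=A(x_0)$. For $\beta\in\Sym$, let $v$ be the solution of
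$$-\dv(A_*\D v)=-\dv(\beta\delta_0)\quad\text{in }\R^d$$
that is homogeneous of degree $1-d$. Define $\Gamma(z)\beta=\D v(z)$ for $z\ne0$. The operator valued function $\Gamma$ is even, real analytic and homogeneous of degree $-d$, and it depends continuously on $A_*$. We do not assume that it is nonzero in every direction. The following lemma is a substitute.

\begin{lem}\label{third}
There is $c_0>0$ with the following property. If $x,y$ lie in a closed ball $b$ of radius $r$, then some $z\in3b$, at distance at least $r$ from $b$, satisfies
$$\min\{\|\Gamma(x-z)\|,\|\Gamma(z-y)\|\}\ge2c_0r^{-d}.$$
\end{lem}

\begin{proof}
Suppose $\Gamma$ vanished off the origin. By homogeneity, the distribution $\D v$ would be a multiple of $\delta_0$, so the Fourier multiplier $\beta\mapsto\widehat{\D v}(\zeta)$ would be constant. But its range is $\{a\otimes\zeta+\zeta\otimes a:a\in\R^d\}$, which depends on $\zeta$.

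By analyticity, the zero set of $\Gamma$ is therefore closed and nowhere dense in $\R^d\setminus\{0\}$. Take $b=\overline{B(0,1)}$, by scaling. The maximum of the displayed quantity over $2\le|z|\le3$ is then a positive continuous function of $(A_*,x,y)$, which ranges over a compact set.
\end{proof}

\begin{prp}\label{rank}
There are $D\ge16$ and $R_0,\delta_0,c_1>0$ such that the following holds for $R\le R_0$ and $A\in\A$. Let $b_1,\dots,b_n$ be balls of radii $r_i$ such that the $Db_i$ are disjoint subsets of $B_5$, and let $s\le\delta_0\min r_i$. Suppose that
\begin{equation}\label{visible}
x_i,y_i\in4b_i,\qquad|x_i-y_i|\ge r_i/2,\qquad\|\Gamma(x_i-y_i)\|\ge c_0r_i^{-d},
\end{equation}
and that $\eta_i:B(y_i,s)\to\Sym$ is continuous and within $\delta_0$ of a constant unit matrix. Then there are basis elements $E_i$ and unit matrices $\beta_i$ such that, with
$$v_j=G\big[-\dv(s^{-d}\varphi_{y_j,s}E_j\eta_j)\big],\qquad T_{ij}=(r_ir_j)^{d/2}\,\beta_i:\D v_j(x_i),$$
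one has $\sigma_{\lceil n/2\rceil}(T)\ge c_1$.
\end{prp}

\begin{proof}
(a) Consider one ball, drop its index, and rescale it to $B(0,1)$. Let $\bar\eta$ be the unit matrix that approximates $\eta$. Any unit matrix is the image of $\bar\eta$ under a symmetric orthogonal operator on $\Sym$. Expanding such an operator in the basis and using \eqref{visible}, we find $E$ with $|\Gamma(x-y)E\bar\eta|\ge4c_1$, where $c_1$ depends only on $c_0$ and $d$.

Let $v^0\in H^1_0(B(0,D))$ solve $Pv^0=-\dv(s^{-d}\varphi_{y,s}E\eta)$ in $B(0,D)$. We claim that
\begin{equation}\label{loc}
|\D v^0(x)|\ge2c_1
\end{equation}
if $D$ is large, and $R_0,\delta_0$ are then small in terms of $D$.

First replace $P$ by $-\dv(A_*\D\,\cdot)$ and the source by $-\dv(E\bar\eta\,\delta_y)$, and call the Dirichlet solution $v^*$. It differs from the whole space solution by a solution of the homogeneous system. The boundary values of the difference are $O(D^{1-d})$, with tangential gradient $O(D^{-d})$. The energy and interior estimates give $\D v^*(x)=\Gamma(x-y)E\bar\eta+O(D^{-d})$.

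Now fix $D$. As $R_0\to0$, the rescaled tensor tends uniformly to $A_*$ with bounded H\"older norm, and the rescaled zero order term tends to $0$. For $g$ in the unit ball of $L^2(B(x,1/8))$, let $w_g$ be the Dirichlet solution of $Pw_g=g$ in $B(0,D)$. Then
$$\int v^0\cdot g=\int s^{-d}\varphi_{y,s}E\eta:\D w_g.$$
The function $w_g$ tends in $H^1$, uniformly in $g$, to its constant coefficient counterpart. By Schauder estimates and interpolation, it does so in $C^1$ near $y$. Hence $v^0-v^*\to0$ in $L^2(B(x,1/8))$ as $R_0,\delta_0\to0$. By the same interpolation the convergence holds in $C^1$ near $x$. This proves \eqref{loc}. Take $\beta=\D v^0(x)/|\D v^0(x)|$.

(b) Give $H_0^1(B_5)$ the scalar product $\mathfrak a$. Let $V$ be the orthogonal complement of $\bigoplus_iH_0^1(Db_i)$; its elements solve the equation in every $Db_i$. We have $v_j=v_j^0+g_j$, where $v_j^0\in H^1_0(Db_j)$ is the local solution from (a) and $g_j\in V$.

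By Lemma \ref{basic}, $\sup_{5b_i}|\D g|\le C(Dr_i)^{-d/2}\|g\|_{\mathfrak a}$ for $g\in V$. So the functional $g\mapsto r_i^{d/2}\beta_i:\D g(x_i)$ has norm at most $CD^{-d/2}$ on $V$. Also
$$\|g_j\|^2_{\mathfrak a}=\mathfrak a(v_j,g_j)=\int s^{-d}\varphi_{y_j,s}E_j\eta_j:\D g_j\le C(Dr_j)^{-d/2}\|g_j\|_{\mathfrak a}.$$
Thus $T$ is the sum of a diagonal matrix with entries at least $2c_1$ and a matrix $T^1$ of scalar products of vectors of length at most $CD^{-d/2}$. The trace norm of $T^1$ is at most $CnD^{-d}$. Hence $\sigma_{n-\lceil n/2\rceil+1}(T^1)\le CD^{-d}\le c_1$ for large $D$. Weyl's inequality for singular values completes the proof.
\end{proof}

We now introduce the control problem. For large $\tau=2^k$, $k\in\mathbb N$, put
$$r_*=\tau^{-d-1},\quad\Lambda=\tau^{d+3},\quad s=\tau^{-d-4},\quad\omega=\omega_{(d+4)k},\quad M=s^{-(4d+7)\omega}.$$
Let $\N=s\Z^d\cap B_2$. Let $\mathfrak B_\tau$ be the set of balls in $B_1$ with centre in $\tau^{-1}\Z^d$ and radius in $\tau^{-1}\mathbb N$.

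The controls form the Hilbert space $\F=\{f\in H^{-1}(B_5):f=0\text{ in }B_3\}$. For $B\in\mathfrak B_\tau$ and $x\in\overline{B_2}$ define
\begin{gather*}
Sf=e^\tau\D Gf|_B\in L^2(B;\Sym),\qquad Jf=(f,Sf),\qquad Q=J^TJ=I+S^TS,\\
\Phi_xf=\D Gf(x),\qquad k_x=JQ^{-1}\Phi_x^T:\Sym\to\F\oplus L^2(B;\Sym).
\end{gather*}
Then $k_x^Tk_y=\Phi_xQ^{-1}\Phi_y^T$, and
\begin{equation}\label{K}
K(x):=\|k_x\|=\sup\{|\D Gf(x)|:\ \|Jf\|\le1\}.
\end{equation}
So $K(x)^{-2}$ is the least energy $\|Jf\|^2$ of a control that produces unit strain at $x$. The function $K$ is continuous and at most $C$. Set $\tK=K+e^{-\tau}$.

We call $A\in\A$ \emph{$\tau$-regular} if, for all $B\in\mathfrak B_\tau$, all $x,y\in\N$ and all basis elements $E$,
\begin{equation}\label{reg}
\Big\|\frac d{d\theta}\Big|_{\theta=0}k_x[A+\theta\varphi_{y,s}E]\Big\|\le M\tK(x).
\end{equation}
This is a relative bound, valid even where $K(x)$ is exponentially small. To show that it is typical we need a Cartan type estimate.

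\begin{lem}\label{cartan}
Let $F$ be a holomorphic map from $\{|\theta|<4\}$ to a Banach space, with $\|F\|\le e^N$ and $\|F(0)\|\ge e^{-N}$, where $N\ge1$. For $p\in(0,1)$, the bound $\|F'(\theta)\|\le C(N/p)^2\|F(\theta)\|$ holds for all $\theta\in[-1,1]$ outside a set of measure at most $p$.
\end{lem}

\begin{proof}
The function $\log\|F\|$ is subharmonic. By Riesz's representation and Jensen's formula (see \cite{GS}), on $\{|\theta|\le2\}$ it equals
$$\int\log|\theta-\zeta|\,\mu(d\zeta)+H(\theta),$$
where $\mu\ge0$ has mass at most $CN$ and $|\nabla H|\le CN$.

Apply the weak type maximal inequality to the projection of $\mu$ on $\R$. For real $\theta$ outside a set of measure $p$, it gives $\mu(|\zeta-\theta|\le t)\le C(N/p)t$ for all $t>0$. For such $\theta\in[-1,1]$ and complex $\theta'$ with $|\theta'-\theta|\le\delta\le1$, the inequality $\log(1+t)\le\sqrt t$ yields
$$\log\frac{\|F(\theta')\|}{\|F(\theta)\|}\le\int\sqrt{\frac\delta{|\theta-\zeta|}}\,\mu(d\zeta)+CN\delta\le C\frac Np\sqrt\delta.$$
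Take $\delta=(p/N)^2$ and use Cauchy's estimate.
\end{proof}

\begin{prp}\label{prob}
Assume {\bf (A)} and let $A=A_0+\xi$. For large $\tau$,
$$\P(A\in\A,\ A\text{ is not $\tau$-regular})\le C\tau^{-3}.$$
\end{prp}

\begin{proof}
Fix $B,x,y,E$, and first consider the family \eqref{cx} through an arbitrary element of $\A$. We extend transposes bilinearly, so that $S$, $S^T$ and $\Phi_x$ are holomorphic in $\theta$. By Lemma \ref{width}, $\sigma_n(S)\le Ce^\tau\exp(-cn^{1/(d-1)})$.

Let $\Delta=\det Q$ be the Fredholm determinant. Both $\Delta$ and $\Delta Q^{-1}$ are holomorphic. The standard bounds for determinants and Horn's inequality \cite{GK} give
$$|\Delta|,\ \|\Delta Q^{-1}\|\le\prod_n\big(1+\sigma_n(S)^2\big)\le\exp(C\tau^d).$$
Put $F=(\Delta k_x,\Delta e^{-\tau})$, with the sum of the two norms. Then $\|F\|\le\exp(C\tau^d)$. For real $\theta$ we have $\Delta\ge1$ and $\|F\|=\Delta\tK(x)\ge e^{-\tau}$.

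Apply Lemma \ref{cartan} to $F$ and to $\Delta$, in the variable $\theta/s$, with $N=C\tau^d$ and $p=s^{\omega+2d+1}$. For $\theta\in[-s,s]$ outside a set of measure $2ps$,
$$\Big\|\frac{dk_x}{d\theta}\Big\|\le\frac{\|F'\|}\Delta+\frac{|\Delta'|\,\|F\|}{\Delta^2}\le Cs^{-1}(N/p)^2\tK(x)\le M\tK(x).$$

Now write $\xi=\xi'+\zeta\varphi_{y,s}E$ as in {\bf (A)}, and condition on $\xi'$. The values of $\zeta$ for which $A\in\A$ form an interval of length at most $C$. Cover it by $C/s$ intervals of length $2s$ centred at its points. The values for which \eqref{reg} fails then have measure at most $Cp$, and so probability at most $Cps^{-\omega}=Cs^{2d+1}$. There are at most $C\tau^{d+1}s^{-2d}$ choices of $(B,x,y,E)$, and $\tau^{d+1}s=\tau^{-3}$.
\end{proof}

The rest of the argument is deterministic.

\begin{prp}\label{prop}
There are $C_*,\tau_0$ such that the following holds for $\tau\ge\tau_0$ and $\tau$-regular $A\in\A$. Let $B=B(a,r)\in\mathfrak B_\tau$ with $r\ge\tau^{-1/4}$, and put $\ep=r\exp(-C_*\omega^{d-1})$. If $u\in\H_4$, $\|u\|_{H^1(B_4)}\le1$ and $|\D u|\le e^{-\tau}$ on $B$, then
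$$|\D u|\le e^{-\sqrt\tau}\quad\text{on }B(a,r+\ep).$$
\end{prp}

\begin{proof}
The constants $c,C$ below do not depend on $C_*$, and $\tau_0$ is chosen last. Put
$$L=\log(Ms^{-2d-1})\le C\omega\log\tau.$$
By the growth condition on $\omega_j$, we may assume $L\le\sqrt\tau$ and $\ep\ge\tau^{-1/2}$.

\medskip\noindent\emph{(a) The logarithm of the energy.} On $B_2$ define
\begin{equation}\label{h}
h(x)=\min_{y\in\overline{B_2}}\big\{-\log\tK(y)+\Lambda|x-y|\big\}.
\end{equation}
This function is $\Lambda$-Lipschitz, and $-C\le h\le-\log\tK\le\tau$.

By \eqref{K} and Lemma \ref{basic}(2), $K\le C\ep^{-d/2}e^{-\tau}$ on $B(a,r-\ep/2)$. Since $\Lambda\ep\gg\tau$, it follows that
\begin{equation}\label{h1}
h\ge\tau/2\quad\text{on }B(a,r-\ep).
\end{equation}
Let $\chi\in C_c^\infty(B_4)$ equal $1$ on $B_3$. The control $f=P(\chi u)$ belongs to $\F$, and satisfies $Gf=\chi u$ and $\|Jf\|\le C$. Hence
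\begin{equation}\label{h2}
h\le C-\log|\D u|\quad\text{on }B_2.
\end{equation}

\noindent\emph{(b) Each level is crossed in few balls.} Let $t\in[\sqrt\tau,\tau/2]$. Call a closed ball $b$ a \emph{$t$-crossing} if its radius is at least $r_*$, $Db\subset B_2$, and $b$ meets both $\{h\le t\}$ and $\{h\ge t+2L\}$. We claim that
\begin{equation}\label{count}
\text{a family of $t$-crossings with disjoint $Db$ has at most $n_t:=Ct^{d-1}$ members.}
\end{equation}

In each ball of the family, apply Lemma \ref{third} to a point where $h\le t$ and a point where $h\ge t+2L$. Compare the value of $h$ at the third point with $t+L$. We obtain $t'\in\{t,t+L\}$ and two points $x,y\in3b$ with
$$h(y)\le t',\qquad h(x)\ge t'+L,$$
which satisfy \eqref{visible} with a factor $2$ to spare in both inequalities. Discarding at most half of the balls, we may assume that $t'$ is the same for all of them. Let $n$ be the number remaining; by volume, $n\le s^{-d}$.

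We move these points to $\N$. Let $y^*$ be a minimizer in \eqref{h} for $h(y)$. Then $|y^*-y|\le(\tau+C)/\Lambda=o(r_*)$ and $\tK(y^*)\ge e^{-t'}$. Minimality also gives $\tK\le3\tK(y^*)$ on $B(y^*,1/\Lambda)$. By Lemma \ref{basic}(2), for every $f\in\F$,
\begin{equation}\label{osc}
\operatorname*{osc}_{B(y^*,2ds)}\D Gf\le C(\Lambda s)^\alpha\tK(y^*)\|Jf\|=C\tau^{-\alpha}\tK(y^*)\|Jf\|.
\end{equation}
For the $i$-th ball, let $x_i,y_i\in\N$ be nearest to $x$ and $y^*$ respectively. Then \eqref{visible} holds. Since $t'\le\tau/2+L$, the term $e^{-\tau}$ in $\tK(y^*)$ is negligible, and \eqref{K} and \eqref{osc} give
\begin{equation}\label{levels}
K(y_i)\ge\tfrac13\tK(y^*)\ge\tfrac13e^{-t'},\qquad\tK(y_i)\le2K(y_i),\qquad\tK(x_i)\le e^{1-t'-L}.
\end{equation}

Let $\bar\eta_j$ be a unit eigenvector of $k_{y_j}^Tk_{y_j}$ with eigenvalue $K(y_j)^2$. Put
$$f_j=Q^{-1}\Phi_{y_j}^T\bar\eta_j,\qquad u_j=Gf_j,\qquad\eta_j=K(y_j)^{-2}\D u_j.$$
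Then $\|Jf_j\|=K(y_j)$ and $\D u_j(x)=k_x^Tk_{y_j}\bar\eta_j$. In particular $\eta_j(y_j)=\bar\eta_j$. By \eqref{osc} and \eqref{levels}, $|\eta_j-\bar\eta_j|\le C\tau^{-\alpha}$ on $B(y_j,s)$. So Proposition \ref{rank} applies. Let $E_j$, $v_j$ and $T$ be as there.

Differentiate $f_j$ and $u_j$ along $A+\theta\varphi_{y_j,s}E_j$ at $\theta=0$, keeping $\bar\eta_j$ fixed. Since $\dot G=-G\dot PG$,
$$\dot u_j=G\dot f_j-s^dK(y_j)^2v_j.$$
Here $\dot f_j\in\F$ is the first component of $\dot k_{y_j}\bar\eta_j$. Moreover $\D\dot u_j(x_i)=(\dot k_{x_i}^Tk_{y_j}+k_{x_i}^T\dot k_{y_j})\bar\eta_j$. Hence \eqref{reg} gives
$$\|\dot f_j\|\le M\tK(y_j),\qquad|\D\dot u_j(x_i)|\le2M\tK(x_i)\tK(y_j).$$
Put $w_j=s^{-d}K(y_j)^{-2}G\dot f_j$, which is a solution in $B_3$. By \eqref{levels}, for all $i,j$,
$$\|w_j\|_{\H_3}\le CMs^{-d}e^{t'},\qquad|\D(v_j-w_j)(x_i)|\le CMs^{-d}e^{-L}.$$

Let $T'$ be the matrix obtained from $T$ by replacing $v_j$ with $w_j$. Then $\|T-T'\|\le CnMs^{-d}e^{-L}\le Cs\le c_1/2$. The matrix $T'$ factors through the restriction $\H_3\to\H_{5/2}$. So Proposition \ref{rank} and Lemma \ref{width} imply
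$$c_1/2\le\sigma_{\lceil n/2\rceil}(T')\le CnMs^{-d}e^{t'}\exp(-cn^{1/(d-1)}).$$
Therefore $n^{1/(d-1)}\le C(t'+L)\le Ct$, which proves \eqref{count}.

\medskip\noindent\emph{(c) A random curve.} Suppose that $|\D u(z)|>e^{-\sqrt\tau}$ for some $z\in B(a,r+\ep)$. Then $r\le|z-a|<r+\ep$. Consider the spheres $\partial B(z,\ell)$ with $8\ep\le\ell\le r/4$. They lie in $B_{3/2}$. Put
$$\lambda=\log\frac r{32\ep}=C_*\omega^{d-1}-\log32,$$
so that $1\le\lambda\le\sqrt\tau$.

By Lemma \ref{basic}(3) and \eqref{h2}, each sphere contains a point $p(\ell)$ with $h(p(\ell))\le t_0:=\sqrt\tau+C$. As $h$ is continuous, we can choose $p(\ell)$ measurably.

Each sphere also contains a cap on which $h\ge\tau/2$, namely the points $q$ for which $q-z$ makes an angle at most $\pi/3$ with $a-z$. Indeed, such points satisfy $|q-a|\le|z-a|-3\ell/8<r-\ep$, so \eqref{h1} applies.

Choose $\ell$ at random with density $1/(\lambda\ell)$. Let $\gamma$ be the half great circle from $p(\ell)$ to its antipode, with a uniformly chosen initial direction. The probability that $\gamma$ meets the cap is at least the normalized area $p_0=p_0(d)>0$ of the cap.

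In spherical coordinates, the expected arc length measure of $\gamma$ has density
$$\nu(x)=c_d\,\lambda^{-1}\ell^{1-d}(\sin\phi)^{2-d}$$
on the shell $8\ep\le\ell\le r/4$, and zero elsewhere. Here $\ell=|x-z|$ and $\phi$ is the angle between $x-z$ and $p(\ell)-z$. Let $d'=d/(d-1)$. Since $(d-2)(1-d')>-1$, direct integration gives $\int\nu^{d'}=C\lambda^{-1/(d-1)}$.

Let $\M$ be the uncentred maximal operator and $g=(\M\nu)^{1/(d-1)}$. By H\"older's inequality and the maximal theorem,
\begin{equation}\label{upper}
\E\int_\gamma g=\int g\nu\le\|\M\nu\|_{d'}^{1/(d-1)}\|\nu\|_{d'}\le C\lambda^{-1/(d-1)}.
\end{equation}

\noindent\emph{(d) The cost of crossing a level.} We show that, for $t_0\le t\le\tau/2-2L$,
\begin{equation}\label{lower}
\E\int_{\gamma\cap\{t<h<t+2L\}}g\ge\frac ct.
\end{equation}
For a ball $b$ write $\pi(b)=\P(\gamma\text{ meets }5Db)$. Consider the $t$-crossings with $\pi(b)\le p_0/(2n_t)$. By Vitali's covering lemma and \eqref{count}, their union is covered by the dilates $5Db$ of at most $n_t$ of them. So with probability at least $p_0/2$, $\gamma$ meets the cap and meets none of these crossings. Fix such a curve, of radius $\ell$.

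The curve contains an arc $\gamma_t$ along which $h$ passes from $t$ to $t+2L$, taking strictly intermediate values in between. Let $l$ be its length. It suffices to show that $\int_{\gamma_t}g\ge c/t$.

Suppose first that $l>\ell/(20D)$. Since $\nu(x)\ge c\lambda^{-1}|x-z|^{1-d}$ on the shell, we have $g\ge c\lambda^{-1/(d-1)}/\ell$ on $\gamma$. Thus $\int_{\gamma_t}g\ge c\lambda^{-1/(d-1)}\ge c/t$.

Otherwise, let $b$ be the closed ball of radius $\max\{l,r_*\}\le\ell/(20D)$ centred at an endpoint of $\gamma_t$. It contains $\gamma_t$ and is a $t$-crossing, so $\pi(b)>p_0/(2n_t)$. Its radius cannot be $r_*$. Indeed, the density of the random radius is at most $1/\ep$, so we would have $\pi(b)\le Cr_*/\ep=o(1/n_t)$. Hence the radius of $b$ is $l$.

Every curve of our family that meets $5Db$ has radius at least $3\ell/4$. It therefore has length at least $5Dl$ inside $10Db$. Consequently
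$$\frac{p_0}{2n_t}<\pi(b)\le\frac1{5Dl}\int_{10Db}\nu\le Cl^{d-1}\inf_b\M\nu.$$
It follows that $\int_{\gamma_t}g\ge l\inf_bg\ge cn_t^{-1/(d-1)}\ge c/t$. This proves \eqref{lower}.

\medskip
Finally, sum \eqref{lower} over $t=t_0+2jL$, $j\ge0$, and compare with \eqref{upper}:
$$\frac c\omega\le\frac{c\log\tau}L\le C\lambda^{-1/(d-1)}.$$
Thus $\lambda\le C\omega^{d-1}$. For large $C_*$ this contradicts the definition of $\lambda$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{T1}.} Consider the countably many admissible triples $(x_0,R,m)$ with rational entries. Call $A$ \emph{regular} if, for each triple with $A\in\A$, it is $\tau$-regular for all large $\tau=2^k$. By Proposition \ref{prob} and the Borel--Cantelli lemma, $A_0+\xi$ is regular almost surely. We show that every regular $A$ has the unique continuation property.

Let $A\in\A$ and $u\in\H_4$ with $\|u\|_{H^1(B_4)}\le1$. Suppose that $\D u=0$ on $B(a,\bar r)$, where $a\in B_{1/4}$ has dyadic coordinates and $0<\bar r\le R/2$. Put $\tau_i=2^{2^i}$, so that $\sqrt{\tau_i}=\tau_{i-1}$, and
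$$r_i=\sup\{r\le R/2:\ |\D u|\le e^{-\tau_i}\text{ on }B(a,r)\}.$$
The sequence $r_i$ is nonincreasing and at least $\bar r$.

For $\tau=\tau_i$, assumption {\bf (A)} gives $\omega=O((\log i)^{1/d})$. Hence $\exp(-C_*\omega^{d-1})=i^{-o(1)}$. Round $r_i$ down to a multiple of $1/\tau_i$ and apply Proposition \ref{prop}. For large $i$ we obtain
$$r_{i-1}\ge\min\{R/2,\ r_i+1/i\}.$$
If some $r_i$ were less than $R/2$, the divergence of $\sum1/i$ would contradict $r_i\ge\bar r$. So $r_i=R/2$ for all $i$, and $\D u=0$ on $B(a,R/2)\supset B_{1/4}$.

Now let $u$ solve \eqref{eq} on a connected open set $U$ where $A$ is positive definite, and let $u$ vanish on a nonempty open set. Every point of $U$ lies in $B_{1/4}$ for some admissible triple with $B_6\subset U$ and $A\in\A$. By what we just proved, the interior of $\{\D u=0\}$ is closed in $U$, and so equals $U$. Thus $u$ is an infinitesimal rigid motion. As it vanishes on an open set, it is zero.\qed

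\medskip\noindent\emph{Proof of Theorem \ref{T2}.} Let $A$ be regular. By compactness and connectedness, finitely many overlapping balls $B_{1/4}$ as above join $B$ to all of $X$.

Since $\omega$ is bounded, each application of Proposition \ref{prop} multiplies the radius by a fixed factor greater than $1$, allowing for rounding, and replaces $\tau$ by $\sqrt\tau$. Hence a number $N$ of successive applications, independent of $u$ and $\tau$, suffices to reach every point of $X$. For $\tau=2^k$, with $k$ a large multiple of $2^N$, the bound $\sup_B|\D u|\le e^{-\tau}$ therefore implies
$$\sup_X|\D u|\le\exp(-\tau^{2^{-N}}).$$
For small $\delta$, take the largest such $\tau\le\log(1/\delta)$. It is at least $2^{-2^N}\log(1/\delta)$, and the assertion follows with $\gamma=2^{-N-1}$. The remaining values of $\delta$ are covered by Lemma \ref{basic}(2), after enlarging $C$.\qed

\medskip\noindent\emph{Proof of Corollary \ref{C}.} Take $\alpha<\min\{r,1\}$, and let $\xi$ be given by \eqref{series}. Both sides of \eqref{reg} depend continuously on $A\in\A$ in the $C^r$ topology. So the tensors that are not regular form a Borel set. By Proposition \ref{prob}, every translate of this set is null for the compactly supported law of $\xi$. Every regular tensor has the unique continuation property.\qed

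\section{Application to Runge approximation}

Unique continuation on all subdomains at once gives the two consequences most often needed in inverse problems. The second follows from the first by the classical duality argument of Lax and Malgrange.

\begin{thm}
Assume {\bf (A)} and let $A=A_0+\xi$ with $A_0\in C^\alpha(\overline\Omega;\Ten)$. Almost surely, the following hold for every Lipschitz domain $W\Subset\Omega$ with $A$ positive definite on $\overline W$, and every nonempty relatively open $\Sigma\subset\partial W$.
\begin{enumerate}
\item[$(1)$] A solution $u\in H^1(W)$ of \eqref{eq} whose displacement $u$ and traction $(A\D u)n$ both vanish on $\Sigma$ is zero.
\item[$(2)$] Suppose that the Dirichlet problem for $P_A$ in $W$ is uniquely solvable, as it always is when $\kappa=0$. Let $U\Subset W$ be a Lipschitz domain with $W\setminus\overline U$ connected. Then every solution in $H^1(U)$ is a limit in $L^2(U)$ of solutions in $H^1(W)$ whose boundary values are supported in $\Sigma$.
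\end{enumerate}
Both statements also hold for a prevalent $A\in C^r(\overline\Omega;\Ten)$, $0<r\le\infty$.
\end{thm}

\begin{proof}
By Theorem \ref{T1} and Corollary \ref{C}, we may assume that $A$ has the unique continuation property.

(1) Take a small ball $b$ centred on $\Sigma$, with $b\cap\partial W\subset\Sigma$ and $A$ positive definite on $b$. The extension of $u$ by zero is a weak solution on the connected open set $W\cup b$. It vanishes on $b\setminus\overline W$, and hence everywhere.

(2) Let $g\in L^2(U)$ be orthogonal to all the solutions used for the approximation. Let $w\in H_0^1(W)$ solve $P_Aw=g1_U$. By Green's formula, the traction of $w$ vanishes on $\Sigma$. Applying (1) in $W\setminus\overline U$, we find $w=0$ there, so that $w|_U\in H_0^1(U)$. For any solution $v\in H^1(U)$, extended to an element of $H^1_0(W)$, this gives
$$\int_Ug\cdot v=\int_U\big(A\D w:\D v-\kappa^2\varrho\,w\cdot v\big)=0.$$
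Hence $v$ lies in the closure of the approximating solutions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} G. Alessandrini, A. Morassi, \emph{Strong unique continuation for the Lam\'e system of elasticity,} Comm. Partial Differential Equations 26 (2001), 1787--1810.

\bibitem{BL} I. Babu\v ska, R. Lipton, \emph{Optimal local approximation spaces for generalized finite element methods with application to multiscale problems,} Multiscale Model. Simul. 9 (2011), 373--406.

\bibitem{DR} B. Dehman, L. Robbiano, \emph{La propri\'et\'e du prolongement unique pour un syst\`eme elliptique: le syst\`eme de Lam\'e,} J. Math. Pures Appl. 72 (1993), 475--492.

\bibitem{GM} M. Giaquinta, L. Martinazzi, \emph{An Introduction to the Regularity Theory for Elliptic Systems, Harmonic Maps and Minimal Graphs,} 2nd ed., Edizioni della Normale, Pisa, 2012.

\bibitem{GK} I. C. Gohberg, M. G. Krein, \emph{Introduction to the Theory of Linear Nonselfadjoint Operators,} Amer. Math. Soc., Providence, 1969.

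\bibitem{GS} M. Goldstein, W. Schlag, \emph{Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues,} Geom. Funct. Anal. 18 (2008), 755--869.

\bibitem{HS} M. Hager, J. Sj\"ostrand, \emph{Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators,} Math. Ann. 342 (2008), 177--243.

\bibitem{HMP} M. Hauck, C. Ma, D. Peterseim, \emph{Local approximation of $A$-harmonic functions and the super-localization conjecture,} arXiv:2610.25230.

\bibitem{HK} J. Heinonen, P. Koskela, \emph{Definitions of quasiconformality,} Invent. Math. 120 (1995), 61--79.

\bibitem{HLNS} N. Honda, C.-L. Lin, G. Nakamura, S. Sasayama, \emph{Unique continuation property of solutions to general second order elliptic systems,} arXiv:1505.04556.

\bibitem{HSY} B. R. Hunt, T. Sauer, J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces,} Bull. Amer. Math. Soc. 27 (1992), 217--238.

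\bibitem{KSS} P.-Z. Kow, M. Salo, H. Shahgholian, \emph{On elastic scattering behavior of corner domains,} arXiv:2609.32148.

\bibitem{LNUW} C.-L. Lin, G. Nakamura, G. Uhlmann, J.-N. Wang, \emph{Quantitative strong unique continuation for the Lam\'e system with less regular coefficients,} Methods Appl. Anal. 18 (2011), 85--92.

\bibitem{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients,} Arch. Rational Mech. Anal. 54 (1974), 105--117.

\bibitem{NW} G. Nakamura, J.-N. Wang, \emph{Unique continuation for the two-dimensional anisotropic elasticity system and its applications to inverse problems,} Trans. Amer. Math. Soc. 358 (2006), 2837--2853.

\bibitem{Pl61} A. Pli\'s, \emph{A smooth linear elliptic differential equation without any solution in a sphere,} Comm. Pure Appl. Math. 14 (1961), 599--617.

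\bibitem{Pl63} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation,} Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 11 (1963), 95--100.

\bibitem{Za} J. Zabczyk, \emph{Mathematical Control Theory: An Introduction,} Birkh\"auser, Boston, 2008.

\end{thebibliography}
\end{document}
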